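\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title{\bf Every convex body is illuminated by $(2+o(1))^n$ directions
\footnote{Keywords: Hadwiger's conjecture, illumination, measures of symmetry.
2020 Mathematics Subject Classification: 52C17, 52A20, 52A40}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Hadwiger's covering conjecture for all convex bodies in $\R^n$ up to a factor of order
$n\log n$, improving the bound $(4-c)^n$ to $(2+o(1))^n$. We also prove the fractional version of the
conjecture exactly, including the case of equality.
\end{abstract}

\section{Introduction. The main theorems.}

Gr\"unbaum's survey \cite{Gr} collects many ways to measure how far a convex body in $\R^n$, that is,
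a compact convex set with interior points, is from being centrally symmetric. One use of such measures
is to carry theorems on symmetric bodies over to all bodies: one chooses a center, replaces the body by
a symmetric one, and pays a price that depends on the measure. In high dimensions this is delicate.
Meyer, Sch\"utt and Werner \cite{MSW} showed that the two most natural centers, the centroid and the
Santal\'o point, can be separated by a fixed proportion of the chord through them. Moreover, the
measures of symmetry defined by volumes can be exponentially small. One would like to know when the price
of asymmetry is real and when it comes from the method.

This question is at its sharpest in Hadwiger's problem. A unit vector $u$ \emph{illuminates} a
boundary point $x$ of a convex body $K$ if $x+tu$ is an interior point of $K$ for some $t>0$. Let $I(K)$
be the least number of directions that illuminate the whole boundary. It is also the least number of
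translates of the interior of $K$, or of smaller positive homothets of $K$, that cover $K$
(see \cite{BK}). Hadwiger \cite{Ha} conjectured in 1957 that $I(K)\le 2^n$, with equality only for
parallelepipeds. The planar case is due to Levi \cite{Le}. For $n=3$ we refer to the recent preprint
\cite{AHZ}.

For large $n$ the estimates start from the work of Rogers \cite{Ro}. Put
$$
\theta_n=n\log n+n\log\log n+5n, \qquad n\geq 3,
$$
and let $N(A,L)$ be the least number of translates of $L$ that cover $A$. For convex bodies $K$ and $L$
one has (see \cite{RZ})
\begin{equation}\label{RogersZong}
N(K,L)\le \theta_n\,\frac{|K-L|}{|L|},
\end{equation}
where $|\cdot|$ is the volume. This gives $I(K)\le 2^n\theta_n$ if $K$ is centrally symmetric. In general
it gives only $I(K)\le\binom{2n}{n}\theta_n$, by the Rogers--Shephard inequality \cite{RS}.

Huang, Slomka, Tkocz and Vritsiou \cite{HSTV} gained a factor $e^{-c\sqrt n}$ in the general case by
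estimating the K\"ovner--Besicovitch measure of symmetry, which is the relative volume of the largest
symmetric body in $K$. Campos, van Hintum, Morris and Tiba \cite{CHMT} bounded this measure in terms of the
isotropic constant. With the solution of the slicing problem by Klartag and Lehec \cite{KL}, their result
gives $I(K)\le(4-c)^n$ for large $n$, where $c>0$ is a small absolute constant. To our knowledge, this is the best
general bound in the literature. We show that the exponential gap between symmetric and arbitrary bodies
is not real.

\begin{thm}\label{Main}
For $n\ge3$ and every convex body $K$ in $\R^n$,
$$
I(K)\le 2^n\,(n\log n+n\log\log n+5n).
$$
\end{thm}

\noindent
The cube shows that the base $2$ is optimal. The proof gives more: (\ref{RogersZong}) remains true when
$K-L$ is replaced by $K+L$. In particular, for every convex body $K$ and $0<\lambda<1$,
$$
N(K,\lambda K)\le\Big(1+\frac1\lambda\Big)^n\theta_n .
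$$

The factor $\theta_n$ disappears when the directions may carry weights. The \emph{fractional
illumination number} $I^*(K)$ is the infimum of $\nu(S^{n-1})$ over all Borel measures $\nu$ on the sphere
such that, for each boundary point of $K$, the directions illuminating it have measure at least $1$.
Nasz\'odi \cite{Na1} proved that $I^*(K)\le2^n$ for symmetric $K$ and conjectured this for all $K$.
Artstein-Avidan and Slomka \cite{AS} settled the case of equality among symmetric bodies and
conjectured the following statement.

\begin{thm}\label{Fractional}
For every convex body $K$ in $\R^n$ we have $I^*(K)\le 2^n$. Equality holds if and only if $K$ is a
parallelepiped.
\end{thm}

\noindent
We do not prove Hadwiger's conjecture itself, but the method locates the remaining difficulty. Call $K$
\emph{isotropic} if the uniform probability measure on $K$ has mean $0$ and identity covariance matrix.
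Every convex body has an isotropic affine image, and $I(K)$ is affinely invariant. The vertices of the
isotropic cube have norm $\sqrt{3n}$. Only extreme points of about this norm can cause trouble.

\begin{thm}\label{Shell}
There are absolute constants $C$ and $n_0$ with the following property. If $n\ge n_0$ and $K$ is an
isotropic convex body in $\R^n$ that has no extreme point $x$ with
$$
\big|\,\|x\|_2-\sqrt{3n}\,\big|<C\,(n\log n)^{1/3},
$$
then $I(K)<2^n$.
\end{thm}

\noindent
All three theorems rest on one observation. If $\mu$ is a probability measure on $K$, then the functions
$$
a\mapsto\mu(a+K)\qquad\mbox{and}\qquad a\mapsto\mu(a-K)
$$
have the same $L_2$-norm. We need a large value of the first one, which is supported in $K-K$. The second
one is supported in $K+K=2K$, whose volume does not depend on the symmetry of $K$.

This identity is the continuous form of the symmetry $E(A,B)=E(A,-B)$ of the additive energy of finite
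sets \cite{TV}. Its use to cover most of a finite set $A$ by about $|A+B|/|B|$ translates of $B$ is a known
tool in sum-product theory, see e.g.\ \cite{Sh}. We are not aware that it has been applied to Hadwiger's
problem. Placing the translates $x+K$, $x\in K$, inside $2K$ is the idea with which Danzer and Gr\"unbaum
\cite{DG} bounded the size of antipodal sets. Our passage from measures to coverings combines the argument
of Rogers \cite{Ro} with a greedy choice, as in \cite{Na2}. Thin shell estimates, which enter
Theorem \ref{Shell}, were first used for this problem in \cite{HSTV}.

\vskip 3mm
\noindent
Our notation is as follows. The Euclidean norm is $\|\cdot\|_2$, its unit ball is $B_2^n$ and its unit
sphere is $S^{n-1}$. The interior and the boundary of $K$ are $\inte K$ and $\partial K$. We write
$A\pm B=\{x\pm y: x\in A,\ y\in B\}$. All measures are Borel measures and all logarithms are natural.

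\vskip 3mm
Let us first see on an example that no estimate for a measure of symmetry can give Theorem \ref{Main}
by the usual route. This route is to choose a centrally symmetric convex body $M\subset K$ and to apply
(\ref{RogersZong}) with $L=M$. Consider the simplex
$$
\Delta=\{x\in\R^n: x_i\ge0,\ x_1+\dots+x_n\le1\},\qquad |\Delta|=\frac1{n!}.
$$
If $M\subset\Delta$ is symmetric about $z$, then $0\le x_i\le2z_i$ for all $x\in M$. Hence
$|M|\le\prod_{i=1}^n2z_i\le(2/n)^n$. By the Brunn--Minkowski inequality,
$$
\left(\frac{|\Delta-M|}{|M|}\right)^{1/n}\ge1+\left(\frac{|\Delta|}{|M|}\right)^{1/n}
\ge1+\frac{n}{2\,(n!)^{1/n}},
$$
and the right hand side tends to $1+\frac e2=2.359\ldots$. Thus no choice of the center leads to the
base $2$.

\vskip 3mm
The following two facts are standard (compare \cite{BK,AS}). We prove them in the form that we need.

\begin{lemma}\label{Standard}
Let $K$ be a convex body in $\R^n$.

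(i) If $m$ translates of $\inte K$ cover the extreme points of $K$, then $I(K)\le m$.

(ii) Let $\beta>0$. Suppose that for every probability measure $\mu$ on $\partial K$ there is
$a\in\R^n$ with $\mu(a+\inte K)>\beta$. Then $I^*(K)<1/\beta$.
\end{lemma}

\noindent
{\bf Proof.}
If a boundary point lies in $a+\inte K$, then $a\neq0$ and $-a/\|a\|_2$ illuminates this point.

(i) Every $x\in\partial K$ can be written as $x=tv+(1-t)y$ with $v$ an extreme point, $y\in K$ and
$0<t\le1$. If $v\in a+\inte K$, then $x-ta=t(v-a)+(1-t)y\in\inte K$. So $-a/\|a\|_2$ illuminates $x$ as well.

(ii) For every $\mu$ there are $a\ne0$ and a continuous function $\varphi:\partial K\to[0,1]$ that
vanishes outside $a+\inte K$ and satisfies $\int\varphi\,d\mu>\beta$. The last inequality persists in a
weak$^*$ neighborhood of $\mu$. By compactness there are finitely many such pairs $(a_j,\varphi_j)$,
$1\le j\le m$, with $\max_j\int\varphi_j\,d\mu>\beta$ for all probability measures $\mu$ on $\partial K$.

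The vectors $(\int\varphi_j\,d\mu)_{j=1}^m$ thus form a compact convex set that is disjoint from
$(-\infty,\beta]^m$. Strict separation gives weights $p_j\ge0$ with sum $1$ and a number $\beta'>\beta$ such
that $\sum_jp_j\int\varphi_j\,d\mu\ge\beta'$ for all $\mu$. Taking point masses, we get
$\sum_jp_j\varphi_j\ge\beta'$ on $\partial K$. Now put the mass $p_j/\beta'$ at the direction $-a_j/\|a_j\|_2$.
This shows that $I^*(K)\le1/\beta'$.
$\square$

\vskip 3mm
The theorems are consequences of the next proposition.

\begin{prop}\label{Key}
Let $K$ and $L$ be convex bodies in $\R^n$.

(i) For every probability measure $\mu$ on $K$ there is $a\in\R^n$ with
$$
\mu(a+\inte L)\ge\frac{|L|}{|K+L|}.
$$
If $K$ is not a parallelepiped, then there is $a\in\R^n$ with $\mu(a+\inte K)>2^{-n}$.

(ii) For $n\ge3$,
$$
N(K,\inte L)\le\theta_n\,\frac{|K+L|}{|L|}.
$$

(iii) Let $n\ge3$, let $K$ be isotropic and let $0<\varepsilon\le1$. Put
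$$
K_\varepsilon=\left\{x\in K:\ \big|\,\|x\|_2-\sqrt{3n}\,\big|\ge\varepsilon\sqrt n\right\}.
$$
Then, with absolute constants $C_1,c_1>0$,
$$
N(K_\varepsilon,\inte K)\le C_1\,2^n\,\theta_n\,e^{-c_1\varepsilon^3\sqrt n}.
$$
\end{prop}

\noindent
{\bf Proof of Theorem \ref{Main}.}
Since $|K+K|=2^n|K|$, this follows from Proposition \ref{Key} (ii) with $L=K$ and
Lemma \ref{Standard} (i).
$\square$

\vskip 3mm
\noindent
{\bf Proof of Theorem \ref{Fractional}.}
If $K$ is not a parallelepiped, then $I^*(K)<2^n$ by Proposition \ref{Key} (i) and
Lemma \ref{Standard} (ii). If $K$ is a parallelepiped, then no direction illuminates two vertices, and the
$2^n$ directions from the vertices to the center illuminate $\partial K$. Hence $I^*(K)=2^n$.
$\square$

\vskip 3mm
\noindent
{\bf Proof of Theorem \ref{Shell}.}
Let $C=(2/c_1)^{1/3}$ and $\varepsilon=C(\log n)^{1/3}n^{-1/6}$. For large $n$ we have $\varepsilon\le1$. By
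assumption, all extreme points of $K$ lie in $K_\varepsilon$. Proposition \ref{Key} (iii) and
Lemma \ref{Standard} (i) give $I(K)\le C_1 2^n\theta_n\,n^{-2}$, which is less than $2^n$ for large $n$.
$\square$

\section{Proof of Proposition \ref{Key}}

We first find one translate of large measure and study the case of equality. Then we pass from measures
to coverings and treat isotropic bodies. The pieces are put together after the last lemma.

\begin{lemma}\label{Energy}
Let $\mu$ be a probability measure on $\R^n$ and let $L$ be a bounded Borel set. Put
$$
F(a)=\mu(a+L),\qquad G(a)=\mu(a-L).
$$
Then
$$
\int_{\R^n}F=\int_{\R^n}G=|L|\qquad\mbox{and}\qquad\int_{\R^n}F^2=\int_{\R^n}G^2 .
$$
\end{lemma}

\noindent
{\bf Proof.}
We have
\begin{equation}\label{FG}
F(a)=\int{\bf 1}_{x-L}(a)\,d\mu(x),\qquad G(a)=\int{\bf 1}_{x+L}(a)\,d\mu(x).
\end{equation}
By Fubini's theorem, both functions have integral $|L|$, and
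\begin{eqnarray*}
\int_{\R^n}F^2&=&\int\!\!\int|(x-L)\cap(y-L)|\,d\mu(x)\,d\mu(y),\\
\int_{\R^n}G^2&=&\int\!\!\int|(x+L)\cap(y+L)|\,d\mu(x)\,d\mu(y).
\end{eqnarray*}
The reflection $a\mapsto x+y-a$ maps $x-L$ onto $y+L$ and $y-L$ onto $x+L$. Therefore the two
integrands are equal.
$\square$

\begin{lemma}\label{OneTranslate}
Let $E$, $L$ and $S$ be bounded Borel sets in $\R^n$ with $|L|>0$, and let $p>0$. Suppose that
$$
|(x+L)\cap S|\ge p\,|L|\qquad\mbox{for all }x\in E.
$$
Then for every probability measure $\mu$ on $E$ there is $a\in\R^n$ with
$$
\mu(a+L)\ge p^2\,\frac{|L|}{|S|}.
$$
\end{lemma}

\noindent
{\bf Proof.}
By (\ref{FG}), $\int_SG=\int|(x+L)\cap S|\,d\mu(x)\ge p|L|$. Lemma \ref{Energy} and the
Cauchy--Schwarz inequality give
$$
\int_{\R^n}F^2=\int_{\R^n}G^2\ge\frac1{|S|}\left(\int_SG\right)^2\ge\frac{p^2|L|^2}{|S|}
=\frac{p^2|L|}{|S|}\int_{\R^n}F .
$$
Since $F\ge0$ and $\int F>0$, the function $F$ cannot be less than $p^2|L|/|S|$ everywhere.
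$\square$

\vskip 3mm
For the case of equality we use the theorem of Danzer and Gr\"unbaum \cite{DG}.

\begin{lemma}\label{Antipodal}
Let $V$ be a finite subset of $\R^n$ whose convex hull $P$ has interior points. Suppose that any two
points of $V$ lie in two different parallel hyperplanes that support $P$. Then $V$ has at most $2^n$
points. If it has $2^n$ points, then $P$ is a parallelepiped.
\end{lemma}

\begin{lemma}\label{Equality}
Let $K$ be a convex body in $\R^n$. Suppose that there is a probability measure $\mu$ on $K$ with
$\mu(a+\inte K)\le2^{-n}$ for all $a\in\R^n$. Then $K$ is a parallelepiped.
\end{lemma}

\noindent
{\bf Proof.}
We use Lemma \ref{Energy} with $L=\inte K$. Since $F\le2^{-n}$, we have
$\int G^2=\int F^2\le2^{-n}|K|$. The function $G$ vanishes outside $2K$ and has integral $|K|$. Thus
$$
\int_{2K}(G-2^{-n})^2=\int_{\R^n} G^2-2^{-n}|K|\le0,
$$
and so
\begin{equation}\label{Flat}
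G=2^{-n}\qquad\mbox{almost everywhere on }2K.
\end{equation}

Let $v$ be an extreme point of $K$. By (\ref{Flat}) there are points $a_j\to2v$ with $G(a_j)=2^{-n}$.
Hence the sets $K\cap(a_j-K)$ have $\mu$-measure at least $2^{-n}$. If $x$ is a limit point of a sequence
$x_j\in K\cap(a_j-K)$, then both $x$ and $2v-x$ belong to $K$, and so $x=v$. By compactness, every
neighborhood of $v$ contains $K\cap(a_j-K)$ for large $j$. It follows that
\begin{equation}\label{Atom}
\mu(\{v\})\ge2^{-n}.
\end{equation}
In particular, $K$ is a polytope with vertices $v_1,\dots,v_m$, where $m\le2^n$.

We show that $m=2^n$. Fix $z\in\inte K$. Every $x\in K$ is a convex combination of the vertices in which
some $v_i$ has weight at least $\frac1m$. Moving the weight $\frac1m$ from $v_i$ to $z$, we get
$x+\frac1m(z-v_i)\in\inte K$. Thus $K$ is covered by the $m$ sets $\frac1m(v_i-z)+\inte K$. Each of them has
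$\mu$-measure at most $2^{-n}$, so $m\ge2^n$.

Finally, let $i\ne j$. By (\ref{FG}) and (\ref{Atom}), $G\ge2\cdot2^{-n}$ on the open subset
$(v_i+\inte K)\cap(v_j+\inte K)$ of $2K$. By (\ref{Flat}) this set is empty. Hence there is a linear
functional $f\ne0$ with
$$
f(v_i)+\max_Kf\le f(v_j)+\min_Kf .
$$
This forces $f(v_i)=\min_Kf$ and $f(v_j)=\max_Kf$. So Lemma \ref{Antipodal} applies to the $2^n$ vertices
of $K$.
$\square$

\vskip 3mm
From now on $n\ge3$ and
$$
\delta=\frac1{n(1+\log n)}.
$$
We need the inequality of Milman and Pajor \cite{MP}: if the centroid of a convex body $L$ in $\R^n$ is
at $0$, then
\begin{equation}\label{MilmanPajor}
|L\cap(-L)|\ge2^{-n}|L|.
\end{equation}
It enters only under a logarithm.

\begin{lemma}\label{Covering}
Let $L$ be a convex body in $\R^n$ with centroid at $0$, let $A$ be a nonempty compact set and let
$Q\ge1$. Put
$$
M=L\cap(-L),\qquad E=A+\delta M,\qquad L'=(1-\delta)\inte L .
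$$
Suppose that for every probability measure $\mu$ on $E$ there is $a\in\R^n$ with
$\mu(a+L')\ge(1-\delta)^n/Q$. Then $N(A,\inte L)\le\theta_nQ$.
\end{lemma}

\noindent
{\bf Proof.}
Let $q=(1-\delta)^n/Q$. The hypothesis, applied to the normalized Lebesgue measure on $E$, gives
$|L'|/|E|\ge q$. This means that $|E|\le Q|L|$.

Put $U_0=E$ and define $U_i=U_{i-1}\setminus(a_i+L')$, where $a_i$ is chosen such that
$|U_i|\le(1-q)|U_{i-1}|$. This is possible by the hypothesis for the normalized Lebesgue measure on
$U_{i-1}$; if $|U_{i-1}|=0$, any $a_i$ will do. For $m=\lceil q^{-1}n\log(2/\delta)\rceil$ we get, with
(\ref{MilmanPajor}),
\begin{equation}\label{Rest}
|U_m|\le e^{-qm}|E|\le\left(\frac\delta2\right)^nQ\,|L|\le Q\,|\delta M|.
\end{equation}

Let $A'$ be the set of points of $A$ that lie in none of the sets $a_i+\inte L$, $1\le i\le m$. If
$x+\delta M$ meets $a_i+L'$, then, as $-M=M\subset L$,
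$$
x\in a_i+(1-\delta)\inte L+\delta M\subset a_i+\inte L .
$$
Therefore $x+\delta M\subset U_m$ for all $x\in A'$. Choose a maximal family of points $x_j\in A'$ for
which the sets $x_j+\delta M$ are pairwise disjoint. By (\ref{Rest}) it has at most $Q$ members. By maximality, the sets
$x_j+2\delta M$ cover $A'$. Since $2\delta<1$, we have $2\delta M\subset\inte L$. Altogether,
$$
N(A,\inte L)\le m+Q\le Q\left((1-\delta)^{-n}\,n\log\frac2\delta+2\right).
$$

It remains to estimate the bracket. Let $\ell=\log n\ge1$. Then
$(1-\delta)^{-n}\le(1-n\delta)^{-1}=1+\frac1\ell$ and $\log\frac2\delta\le\ell+\log(4\ell)$. Also
$\log(4\ell)\le\ell\log4$. Hence the bracket is at most
$$
n\,(\ell+\log\ell+1+2\log4)+2\le\theta_n. \qquad\square
$$

\vskip 3mm
Now let $K$ be isotropic and let $X$ be a random vector uniformly distributed in $K$. Kannan, Lov\'asz
and Simonovits \cite{KLS} proved that $K\subset(n+1)B_2^n$. Consequently,
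\begin{equation}\label{Radius}
\delta K\subset B_2^n .
\end{equation}
By the theorem of Gu\'edon and Milman \cite{GM}, there are absolute constants $C_0\ge1$ and
$0<c_0\le1$ such that
\begin{equation}\label{ThinShell}
\mathbb P\left(\big|\,\|X\|_2-\sqrt n\,\big|\ge t\sqrt n\right)\le C_0\,e^{-c_0t^3\sqrt n},
\qquad0\le t\le1.
\end{equation}
We fix a constant $C_2\ge70$ with $C_0\exp(-10^{-6}c_0C_2)\le\frac14$.

\begin{lemma}\label{OffShell}
Let $0<\varepsilon\le1$ with $\varepsilon^3\sqrt n\ge C_2$, and let $x\in K_\varepsilon+B_2^n$. Then
$Y=x+(1-\delta)X$ satisfies
$$
\mathbb P\left(\big|\,\|Y\|_2-2\sqrt n\,\big|\ge\frac{\varepsilon\sqrt n}4\right)\ge\frac12 .
$$
\end{lemma}

\noindent
{\bf Proof.}
Note that $\varepsilon\sqrt n\ge70$. By Chebyshev's inequality and (\ref{ThinShell}), the inequalities
$$
|\langle x,X\rangle|\le2\|x\|_2\qquad\mbox{and}\qquad
\big|\,\|X\|_2-\sqrt n\,\big|\le\frac{\varepsilon\sqrt n}{100}
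$$
hold simultaneously with probability at least $\frac12$. Assume that they hold, and put
$$
\rho=\left(\|x\|_2^2+(1-\delta)^2\|X\|_2^2\right)^{1/2},\qquad\psi(r)=(r^2+n)^{1/2}.
$$
Then $\big|\,\|Y\|_2^2-\rho^2\big|\le4\|x\|_2\le4\rho$, so that $\big|\,\|Y\|_2-\rho\big|\le4$. By
(\ref{Radius}),
$$
\big|\rho-\psi(\|x\|_2)\big|\le\big|(1-\delta)\|X\|_2-\sqrt n\,\big|\le\frac{\varepsilon\sqrt n}{100}+1 .
$$

The function $\psi$ is increasing on $[0,\infty)$, its derivative is at least $1/\sqrt2$ on
$[\sqrt n,\infty)$, and $\psi(\sqrt{3n})=2\sqrt n$. Moreover,
$$
\big|\,\|x\|_2-\sqrt{3n}\,\big|\ge\varepsilon\sqrt n-1\ge\frac{\varepsilon\sqrt n}2
\qquad\mbox{and}\qquad\sqrt{3n}-\frac{\varepsilon\sqrt n}2\ge\sqrt n .
$$
Thus $\big|\psi(\|x\|_2)-2\sqrt n\,\big|\ge\varepsilon\sqrt n/3$. Combining the three estimates,
$$
\big|\,\|Y\|_2-2\sqrt n\,\big|\ge\frac{\varepsilon\sqrt n}3-\frac{\varepsilon\sqrt n}{100}-5
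\ge\frac{\varepsilon\sqrt n}4 .\qquad\square
$$

\vskip 3mm
\noindent
{\bf Proof of Proposition \ref{Key}.}
(i) For $x\in K$ we have $x+\inte L\subset K+L$. So the first assertion is Lemma \ref{OneTranslate},
applied to the sets $K$, $\inte L$ and $K+L$ with $p=1$. The second assertion is Lemma \ref{Equality}.

\vskip 2mm
(ii) We may assume that the centroid of $L$ is at $0$. Take $A=K$ and $Q=|K+L|/|L|\ge1$, and let $M$, $E$
and $L'$ be as in Lemma \ref{Covering}. For $x\in E$,
$$
x+L'\subset K+\delta L+(1-\delta)L=K+L .
$$
By Lemma \ref{OneTranslate} with $S=K+L$ and $p=1$, every probability measure on $E$ gives mass at least
$|L'|/|K+L|=(1-\delta)^n/Q$ to some translate of $L'$. Now Lemma \ref{Covering} yields (ii).

\vskip 2mm
(iii) Put $c_1=c_0/512$ and $C_1=\max\{4C_0,e^{c_1C_2}\}$. If $\varepsilon^3\sqrt n<C_2$, the claim follows
from (ii) with $L=K$. So let $\varepsilon^3\sqrt n\ge C_2$. We may assume that $K_\varepsilon$ is not empty.
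Take $A=K_\varepsilon$ and $L=K$, let $M$, $E$ and $L'$ be as in Lemma \ref{Covering}, and put
$$
S=\left\{y\in2K:\ \big|\,\|y\|_2-2\sqrt n\,\big|\ge\frac{\varepsilon\sqrt n}4\right\}.
$$
By (\ref{ThinShell}) with $t=\varepsilon/8$,
$$
|S|\le C_0\,2^n\,e^{-c_1\varepsilon^3\sqrt n}\,|K| .
$$
Let $x\in E$. Then $x+L'\subset2K$, and $x\in K_\varepsilon+B_2^n$ by (\ref{Radius}). Hence
Lemma \ref{OffShell} gives $|(x+L')\cap S|\ge\frac12|L'|$. By Lemma \ref{OneTranslate} with $p=\frac12$,
every probability measure on $E$ gives mass at least
$$
\frac{|L'|}{4|S|}\ge\frac{(1-\delta)^n}{Q},\qquad\mbox{where}\quad
Q=4C_0\,2^n\,e^{-c_1\varepsilon^3\sqrt n}\ge1,
$$
to some translate of $L'$. Lemma \ref{Covering} now yields (iii).
$\square$

\begin{thebibliography}{99}

\bibitem{AHZ} D. Aiger, S. Har-Peled and G. \v{Z}u\v{z}i\'c,
{\em Hadwiger's covering conjecture in three dimensions}, arXiv:2611.32334.

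\bibitem{AS} S. Artstein-Avidan and B. A. Slomka,
{\em On weighted covering numbers and the Levi--Hadwiger conjecture}, Israel J. Math. 209 (2015), 125--155.

\bibitem{BK} K. Bezdek and M. A. Khan,
{\em The geometry of homothetic covering and illumination}, in: Discrete Geometry and Symmetry,
Springer, 2018, 1--30.

\bibitem{CHMT} M. Campos, P. van Hintum, R. Morris and M. Tiba,
{\em Towards Hadwiger's conjecture via Bourgain slicing}, Int. Math. Res. Not. (2024), 8282--8295.

\bibitem{DG} L. Danzer and B. Gr\"unbaum,
{\em \"Uber zwei Probleme bez\"uglich konvexer K\"orper von P. Erd\H{o}s und von V. L. Klee},
Math. Z. 79 (1962), 95--99.

\bibitem{Gr} B. Gr\"unbaum,
{\em Measures of symmetry for convex sets}, Proc. Sympos. Pure Math. 7 (1963), 233--270.

\bibitem{GM} O. Gu\'edon and E. Milman,
{\em Interpolating thin-shell and sharp large-deviation estimates for isotropic log-concave measures},
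Geom. Funct. Anal. 21 (2011), 1043--1068.

\bibitem{Ha} H. Hadwiger,
{\em Ungel\"oste Probleme Nr. 20}, Elem. Math. 12 (1957), 121.

\bibitem{HSTV} H. Huang, B. A. Slomka, T. Tkocz and B.-H. Vritsiou,
{\em Improved bounds for Hadwiger's covering problem via thin-shell estimates},
J. Eur. Math. Soc. 24 (2022), 1431--1448.

\bibitem{KLS} R. Kannan, L. Lov\'asz and M. Simonovits,
{\em Isoperimetric problems for convex bodies and a localization lemma},
Discrete Comput. Geom. 13 (1995), 541--559.

\bibitem{KL} B. Klartag and J. Lehec,
{\em Affirmative resolution of Bourgain's slicing problem using Guan's bound},
Geom. Funct. Anal. 35 (2025).

\bibitem{Le} F. W. Levi,
{\em \"Uberdeckung eines Eibereiches durch Parallelverschiebung seines offenen Kerns},
Arch. Math. 6 (1955), 369--370.

\bibitem{MSW} M. Meyer, C. Sch\"utt and E. M. Werner,
{\em A convex body whose centroid and Santal\'o point are far apart}, arXiv:1001.0714.

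\bibitem{MP} V. D. Milman and A. Pajor,
{\em Entropy and asymptotic geometry of non-symmetric convex bodies}, Adv. Math. 152 (2000), 314--335.

\bibitem{Na1} M. Nasz\'odi,
{\em Fractional illumination of convex bodies}, Contrib. Discrete Math. 4 (2009), 83--88.

\bibitem{Na2} M. Nasz\'odi,
{\em On some covering problems in geometry}, Proc. Amer. Math. Soc. 144 (2016), 3555--3562.

\bibitem{Ro} C. A. Rogers,
{\em A note on coverings}, Mathematika 4 (1957), 1--6.

\bibitem{RS} C. A. Rogers and G. C. Shephard,
{\em The difference body of a convex body}, Arch. Math. 8 (1957), 220--233.

\bibitem{RZ} C. A. Rogers and C. Zong,
{\em Covering convex bodies by translates of convex bodies}, Mathematika 44 (1997), 215--218.

\bibitem{Sh} C.-Y. Shen,
{\em Quantitative sum product estimates on different sets}, Electron. J. Combin. 15 (2008), Note 40.

\bibitem{TV} T. Tao and V. Vu,
{\em Additive Combinatorics}, Cambridge University Press, 2006.

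\end{thebibliography}

\end{document}
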